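\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cJ}{\mathcal J}
\newcommand{\res}{\mathrm{res}}

\begin{document}

\title{Smooth versus Analytic Integrability near an Elliptic Equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when a real analytic Hamiltonian which is smoothly integrable near a nonresonant, isoenergetically nondegenerate elliptic equilibrium must be analytically integrable. Outside a borderline case of codimension one, the answer is given by the signs of the components of a vector formed from the first two Birkhoff invariants. If the signs agree, a nondegenerate set of $C^2$ first integrals forces a convergent Birkhoff normalization. If they do not, there are analytic Hamiltonians with a $C^\infty$ Birkhoff normalization and a divergent Birkhoff normal form. The proofs use a Newton scheme controlled on the real domain, the two-constants theorem, and the Newlander--Nirenberg theorem.
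\end{abstract}

\maketitle

\section{Introduction}

This paper is about the following question: \emph{if a real analytic Hamiltonian is smoothly integrable near a nonresonant elliptic equilibrium, is it analytically integrable?}

Let $I_j=(q_j^2+p_j^2)/2$ be the actions on $\R^{2n}$, $n\geq2$. In suitable analytic canonical coordinates centered at the equilibrium $O$, such a Hamiltonian reads
\begin{equation}\label{eq:H}
H=\omega\cdot I+\tfrac12\, I\cdot AI+O\big(|(q,p)|^5\big),
\end{equation}
where $k\cdot\omega\neq0$ for all $k\in\Z^n\setminus\{0\}$ and $A$ is symmetric. We assume Arnold's \emph{isoenergetic nondegeneracy} condition, that the matrix $\left(\begin{smallmatrix}A&\omega\\ \omega^T&0\end{smallmatrix}\right)$ is invertible. There is then a unique $v\in\R^n$ with
\begin{equation}\label{eq:v}
\omega\cdot v=1,\qquad Av\in\R\omega .
\end{equation}
A (smooth or analytic) \emph{Birkhoff normalization} is a (smooth or analytic) symplectic germ $\Phi$ fixing $O$ such that $H\circ\Phi$ is a function of $I$. The Taylor series of this function is the \emph{Birkhoff normal form} of $H$.

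\begin{thm}\label{thm:main}
Let $\omega$, $A$ and $v$ be as above.
\begin{enumerate}
\item[i)] $($equal signs$)$ Suppose that $v_1,\dots,v_n$ are all positive or all negative. If a real analytic Hamiltonian \eqref{eq:H} has $n$ first integrals of class $C^2$ near $O$ whose Hessians at $O$ are linearly independent, then it has an analytic Birkhoff normalization.
\item[ii)] $($mixed signs$)$ Suppose that $v_iv_j<0$ for some $i,j$. Then there is a real analytic Hamiltonian \eqref{eq:H} which has a $C^\infty$ Birkhoff normalization, but whose Birkhoff normal form diverges. The further terms of this normal form can be prescribed up to any finite order.
\end{enumerate}
\end{thm}

Neither part involves an arithmetic condition on $\omega$. The Hamiltonians in ii) have $n$ commuting smooth first integrals with independent Hessians, and all their orbits near $O$ are quasi-periodic. Yet they do not have $n$ independent analytic first integrals. Indeed, Ito's theorem \cite{Ito} says that an analytic Hamiltonian with $n$ functionally independent analytic first integrals near a nonresonant equilibrium has a convergent normalization.

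The sign condition has a simple meaning. The resonant hypersurfaces which pass close to $0$ in the space of actions are almost parallel to $v$, and real motions only see the orthant $\{I_j\geq0\}$. In case i) all these hypersurfaces cross the orthant, so real first integrals give information about each of them. In case ii) infinitely many of them miss it, and they can carry an obstruction which is invisible in the real domain.

The analytic and the smooth theories of integrable equilibria have developed in parallel. In the analytic case, integrability implies normalization by results of R\"ussmann \cite{Russmann}, Vey \cite{Vey}, Ito \cite{Ito} and Zung \cite{Zung}. In the smooth elliptic case, Eliasson \cite{Eliasson} proved this for commuting integrals with independent Hessians, and some such hypothesis is necessary \cite{ZungSmooth}. Analytic systems which are smoothly but not analytically integrable were found by Bolsinov and Taimanov \cite{BT} in a global setting, and near an equilibrium by Gorni and Zampieri \cite{GZ} and Yoshino \cite{Yoshino}. In these local examples the equilibrium is resonant. For nonresonant elliptic equilibria, generic divergence of the normalization is due to Siegel \cite{Siegel}. Divergence of the normal form itself was studied by P\'erez-Marco \cite{PM} and established by Gong \cite{Gong}, Krikorian \cite{Krikorian} and Fayad \cite{Fayad}. These results do not provide smoothly integrable examples. To our knowledge, neither part of Theorem~\ref{thm:main} was known.

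Several ideas in the proof are borrowed. Part i) makes quantitative Poincar\'e's argument that first integrals force the resonant Fourier coefficients of a perturbation to vanish \cite[Chapter~V]{Poincare}, and inserts it in a Kolmogorov--Arnold iteration. Harmonic measure estimates were combined with such iterations in \cite{Krikorian}. Part ii) follows the principle that divergence is caused by resonances materialized in the complex domain \cite{IP}; see also \cite{GvS} for the Birkhoff series as the expansion of a function with poles at the resonances. Realizing gluing data by the Newlander--Nirenberg theorem is a method used by Martinet and Ramis \cite{MR}, and for symplectic maps by Berger \cite{Berger}.

Section~\ref{sec:prelim} collects the elementary tools. The two parts of Theorem~\ref{thm:main} are proved in Section~\ref{sec:proof}. In Section~\ref{sec:maps} we show that for area-preserving maps the phenomenon of part ii) occurs at every irrational rotation number, and we discuss the borderline case.

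\section{Preliminary results}\label{sec:prelim}

\subsection{Fourier series}
On $\C^{2n}$ we use the coordinates $z_j=(q_j+ip_j)/\sqrt2$ and $w_j=(q_j-ip_j)/\sqrt2$, so that $I_j=z_jw_j$. The real space is the fixed set of $\sigma(z,w)=(\bar w,\bar z)$. A holomorphic function or map is called \emph{real} if it commutes with the conjugations. The Poisson bracket is $\{f,g\}=i\sum(f_{z_j}g_{w_j}-f_{w_j}g_{z_j})$. Where all $I_j\neq0$, we have angles $\theta_j$ given by $z_j=\sqrt{I_j}e^{i\theta_j}$, $w_j=\sqrt{I_j}e^{-i\theta_j}$. The Liouville form $I\cdot d\theta=\frac1{2i}(w\cdot dz-z\cdot dw)$ is defined everywhere. For $k\in\Z^n$ put
\[
|k|=\sum|k_j|,\qquad \xi_k=\prod_{k_j>0}z_j^{k_j}\prod_{k_j<0}w_j^{-k_j},\qquad\text{so that}\quad \{\xi_k,h(I)\}=i(k\cdot\nabla h)\,\xi_k .
\]

Let $D\subset\C^n$ be an open set on which $|I_j|<R^2$, and let
\[
W(D,R)=\{(z,w) : I\in D,\ |z_j|<R,\ |w_j|<R\}.
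\]
A bounded holomorphic function $f$ on $W(D,R)$ has an expansion
\begin{equation}\label{eq:fourier}
f=\sum_k f_k(I)\,\xi_k,\qquad \sup_D|f_k|\leq R^{-|k|}\sup|f|,
\end{equation}
with $f_k$ holomorphic on $D$. To see this, take the $k$-th Fourier component of $f$ for the action of the $n$-torus, and divide it by $\xi_k$ on the set where $z_j\neq0$ for $k_j\geq0$ and $w_j\neq0$ for $k_j<0$. The quotient is invariant, so it is a holomorphic function of $I$. The estimate follows by letting the moduli of these $n$ coordinates tend to $R$.

\subsection{Averaging}
Let $\varphi^\tau$ be the Hamiltonian flow of a function $g$, and suppose that $\{g,h\}=f-f_0-f^{\res}$ for some function $f^{\res}$. Taylor's formula gives
\begin{equation}\label{eq:lie}
(h+f)\circ\varphi^1=h+f_0+f^{\res}+\int_0^1\big\{\tau f+(1-\tau)(f_0+f^{\res}),\,g\big\}\circ\varphi^\tau\,d\tau .
\end{equation}
The next lemma is the classical averaging with one angle.

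\begin{lem}\label{lem:average}
Let $D'\Subset D$ be bounded domains invariant under conjugation, and let $R'<R$, with $|I_j|<R'^2$ on $D$. Let $h$ be real holomorphic on $D$ with $|k\cdot\nabla h|\geq\beta>0$. Let $f=\sum_{l\in\Z k}f_l\xi_l$ be real holomorphic on $W(D,R)$ with $|f|\leq\varepsilon$. If $\varepsilon$ is small, there is a real holomorphic symplectic map $\phi\colon W(D',R')\to W(D,R)$ such that
\[
(h+f)\circ\phi=h_1(I),\qquad |\phi-\mathrm{id}|+|h_1-h|\leq C\varepsilon .
\]
It preserves the functions $l\cdot I$ with $l\perp k$, and the integrals of $I\cdot d\theta$ over closed loops. The constants depend only on the domains, $k$ and $\beta$.
\end{lem}

\begin{proof}
Apply \eqref{eq:lie} with $f^{\res}=0$ and $g=\sum_{l\neq0}f_l\xi_l/(i\,l\cdot\nabla h)$. By \eqref{eq:fourier} and Cauchy's estimates, after shrinking $D$ and $R$ by $\delta$, the map $\varphi^1$ is $C\delta^{-C}\varepsilon$-close to the identity. The new perturbation is at most $C\delta^{-C}\varepsilon^2$, and again has harmonics only in $\Z k$. The function $k\cdot\nabla h$ changes by at most $C\varepsilon/\delta$. If we repeat this step, halving $\delta$ each time, the errors decrease superexponentially, $|k\cdot\nabla h|$ stays above $\beta/2$, and the compositions converge. Each flow has the two stated invariance properties.
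\end{proof}

\subsection{Propagation of smallness}
Let $V$ be the complexification of a Euclidean space of dimension $n-1$. Fix $0<s_*\leq1/4$, and for $s\leq 2s_*$ put
\begin{gather*}
D_s=\{(x,y)\in V\times\C : |x|<s,\ |y-1|<2+s\},\\
D_s^\R=\{(x,y)\text{ real} : |x|<s,\ |y-1|<s\}.
\end{gather*}

\begin{lem}\label{lem:two}
For $0<\nu<1$ there is $c=c(\nu,s_*)>0$ with the following property. Let $s_*\leq s\leq2s_*$ and $0<\delta\leq s_*/2$. Let $F$ be holomorphic on $D_s$, with $|F|\leq1$ on $D_s$ and $|F|\leq\eta$ on $D_s^\R$. Then
\begin{enumerate}
\item[a)] $|F|\leq\eta^{1-\nu}$ on the complex $c\delta$-neighborhood of $D^\R_{s-\delta}$;
\item[b)] $|F|\leq\eta^{\tau}$ on $D_{s-\delta}$ for $0\leq\tau\leq c\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume $\eta<1$. A point as in a) has the form $p+i\tau e$, where $p\in D^\R_{s-\delta/2}$, $e$ is a real unit vector and $0\leq\tau\leq c\delta$. The disc of radius $\delta/2$ about $p$ in the line $p+\C e$ lies in $D_s$, and its real diameter lies in $D_s^\R$. For $c$ small, the harmonic measure of the diameter in the half-disc, seen from our point, exceeds $1-\nu$. So a) follows from the two-constants theorem.

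In particular $|F|\leq\eta^{1/2}$ on a ball of fixed radius about $(0,1)$. Hadamard's three circles theorem on the complex lines through $(0,1)$ then gives b).
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{The case of equal signs}
Replacing $H$ by $-H$ if necessary, we assume that all $v_j>0$. The lowest order terms of the equation $\{G_j,H\}=0$ show that a $C^2$ first integral $G_j$ has no linear part, and that its quadratic part commutes with $\omega\cdot I$. By nonresonance this part is linear in $I$. After an affine change, our integrals therefore form a map $G$ whose $2$-jet at $O$ is $I$.

For small $r>0$, replace $H$ and $G$ by $r^{-2}H(\sqrt r\,\cdot)$ and $r^{-1}G(\sqrt r\,\cdot)$. Then
\begin{equation}\label{eq:scaled}
H=\frac{\omega\cdot I}{r}+\frac12\,I\cdot AI+f .
\end{equation}
As $r\to0$, we have $f\to0$ uniformly on bounded complex sets, and $G\to I$ in $C^2$ on bounded real sets. It suffices to normalize \eqref{eq:scaled} for one value of $r$. No constant below depends on $r\in(0,1]$.

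Take $V=\{x\in\C^n : v\cdot x=0\}$. By isoenergetic nondegeneracy, the map
\[
\Lambda(I)=\big(AI-(v\cdot AI)\,\omega,\ \omega\cdot I\big)
\]
is an isomorphism from $\C^n$ to $V\times\C$, and $\Lambda(v)=(0,1)$. Since $v$ lies in the open positive orthant, we can fix small $s_*,c_0>0$ and $M\geq2$ as follows. Every real holomorphic map $\iota\colon D_s\to\C^n$ with $s_*\leq s\leq2s_*$ and $\|\iota-\Lambda^{-1}\|_{C^1}\leq c_0$ is a uniformly bi-Lipschitz embedding, $\iota(D_{s_*})$ contains a fixed neighborhood of $0$, and
\[
|I_j|\leq M^2\ \text{ on }\iota(D_s),\qquad I_j\geq M^{-2}\ \text{ on }\iota(D_s^\R).
\]
This is the only place where the sign condition is used. Put $\nu=1/(80n+40)$, and fix $R$ with $R^\nu\geq4M^2$. Given $\iota$, let
\[
W_s=W\big(\iota(D_s),R+s\big),\qquad T_s=\{\text{real points with } I\in\iota(D_s^\R)\}.
\]
Thus $W_s$ is a complex neighborhood of $O$, and $T_s\subset W_s$ is a union of real Lagrangian tori. The $c\delta$-neighborhood of $W_{s-\delta}$ lies in $W_s$, and the real $c\delta$-neighborhood of $T_{s-\delta}$ lies in $T_s$. Through $\iota$, we regard functions of $I$ as functions on $D_s$.

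A \emph{datum} of level $s$, size $\eta$ and deviation $\Delta\leq c_0$ consists of real holomorphic $\iota$ and $m$ on $D_s$, $h$ on $\iota(D_s)$ and $f$ on $W_s$, together with a $C^2$ map $G\colon T_s\to\R^n$, such that
\begin{gather*}
\nabla h\circ\iota=m(x,y)\,(\omega/r+x),\qquad \{G,h+f\}=0,\\
|f|\leq1\ \text{ on }W_s,\qquad |f|\leq\eta\ \text{ on }T_s,\\
\|\iota-\Lambda^{-1}\|_{C^1}\leq\Delta,\qquad |m-1|\leq\Delta,\qquad \|G-I\|_{C^2}\leq\Delta .
\end{gather*}
The last norm is taken in the variables $(I,\theta)$. We have $k\cdot\nabla h=m\lambda_k$, where
\[
\lambda_k=k\cdot\omega/r+k\cdot x .
\]
So the resonances $\Sigma_k=\{\lambda_k=0\}$ are affine hyperplanes with real equations. If $k'$ is the orthogonal projection of $k$ to $V$, then $\omega\cdot v=1$ implies
\begin{equation}\label{eq:k}
|k|\leq C\big(|k'|+|k\cdot\omega|\big).
\end{equation}

Fix a datum and a number $\delta>0$ such that
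\begin{equation}\label{eq:small}
s-8\delta\geq s_*,\qquad \Delta+\delta\leq c_0,\qquad \eta^{c_1\delta}\leq\delta^{C_1},
\end{equation}
where $c_1$ is a sufficiently small constant and $C_1$ a sufficiently large one. We write $X\lesssim Y$ for $X\leq C\delta^{-C}Y$. Here $c$ and $C$ denote positive constants depending only on $\omega$ and $A$.

\begin{lem}\label{lem:size}
Let $s_*+\delta\leq t\leq s$. Let $a_k$ be holomorphic on $D_t$, with
\begin{equation}\label{eq:size}
|a_k|\leq(R+t)^{-|k|}\ \text{ on }D_t,\qquad |a_k|\leq\eta' M^{|k|}\ \text{ on }D_t^\R .
\end{equation}
Then $a=\sum a_k\xi_k$ satisfies $|a|\lesssim\eta'^{\,c\delta}$ on $W_{t-\delta}$, and $|a|\lesssim\eta'^{\,1-\nu}$ on the complex $c\delta$-neighborhood of $T_{t-\delta}$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:two} to $(R+t)^{|k|}a_k$. On $W_{t-\delta}$, with $\tau=c\delta$, we get
\[
|a_k\xi_k|\leq\eta'^{\,\tau}\Big[\big(M(R+t)\big)^\tau\,\frac{R+t-\delta}{R+t}\Big]^{|k|},
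\]
and the bracket is at most $1-\delta/(4R)$ if $c$ is small. Near $T_{t-\delta}$ we have $|z_j|,|w_j|\leq2M$, so $|a_k\xi_k|\leq\eta'^{\,1-\nu}(2M^2R^{-\nu})^{|k|}\leq\eta'^{\,1-\nu}2^{-|k|}$. Now sum over $k$.
\end{proof}

The coefficients of $f$ satisfy \eqref{eq:size} with $t=s$ and $\eta'=\eta$, by \eqref{eq:fourier} and because $|\xi_k|\geq M^{-|k|}$ on $T_s$. The first integrals give a better bound on the real resonances.

\begin{lem}\label{lem:poincare}
For $k\neq0$ we have $|f_k|\lesssim\eta^{1+4\nu}M^{|k|}$ on $\Sigma_k\cap D^\R_{s-3\delta}$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:size} and Cauchy's estimates, $|df|\lesssim\eta^{1-\nu}$ on $T_{s-\delta}$. Write $G=\sum\hat G_k(I)e^{ik\cdot\theta}$ and $\tilde G=G-\hat G_0$. From $\{G,h\}=-\{G,f\}$ we get
\[
|\lambda_k\hat G_k|\lesssim\eta^{1-\nu}\quad\text{on }D^\R_{s-\delta}.
\]
Let $k\neq0$. Within distance $\eta^{1/4}$ of any point of $D^\R_{s-2\delta}$ there is a real point where $|\lambda_k|\geq c\eta^{1/4}$. Indeed, if $|k'|$ is below a small constant, then $|\lambda_k|\geq c$ everywhere by \eqref{eq:k}; otherwise we move in one of the directions $\pm k'$. The $\hat G_k$ are uniformly Lipschitz, so $|\hat G_k|\lesssim\eta^{1/4}$ on $D^\R_{s-2\delta}$.

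The Fej\'er mean of order $K$ in $\theta$ differs from $G$ by at most $CK^{-1/2}$. Taking $K=\lceil\eta^{-1/(4n+2)}\rceil$, we obtain
\[
|\tilde G|\lesssim K^n\eta^{1/4}+K^{-1/2}\lesssim\eta^{10\nu}\quad\text{on }T_{s-2\delta}.
\]
As $\tilde G$ is bounded in $C^2$, Taylor's formula with step $\eta^{5\nu}$ gives $|d\tilde G|\lesssim\eta^{5\nu}$ on $T_{s-3\delta}$. On this set, therefore,
\[
\big|\{\hat G_0,f\}+\{\tilde G,h\}\big|=\big|\{\tilde G,f\}\big|\lesssim\eta^{1+4\nu}.
\]
Take the $k$-th Fourier coefficient at a point of $\Sigma_k$. The coefficient of $\{\tilde G,h\}$ vanishes. That of $\{\hat G_0,f\}$ has norm $|d\hat G_0(k)|\,|f_k\xi_k|$. Since $d\hat G_0$ is close to the identity, $|d\hat G_0(k)|\geq1/2$, and the lemma follows.
\end{proof}

\begin{lem}\label{lem:step}
Under \eqref{eq:small}, there are a datum $(\iota^+,m^+,h^+,f^+,G^+)$ of level $s-8\delta$, size $\eta^{1+\nu}$ and deviation $\Delta+\delta$, and a real holomorphic symplectic map $\varphi\colon W^+_{s-8\delta}\to W_s$, such that $(h+f)\circ\varphi=h^++f^+$.
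\end{lem}

\begin{proof}
Put $t=s-3\delta$, and call $k\neq0$ \emph{resonant} if $\Sigma_k$ meets $D_t$.

If $k$ is not resonant, then $|k\cdot\omega|/r\geq t|k'|$. By \eqref{eq:k}, we then have $|\lambda_k|\geq c\delta$ on $D_{t-\delta}$. In this case we put $f_k^{\res}=0$.

If $k$ is resonant, then $|k\cdot\omega|\leq|k'|$, so $|k'|\geq c$. In suitable real orthonormal coordinates $x=(x_1,x')$ on $V$, we have $\lambda_k=|k'|(x_1-b)$ with $b$ real and $|b|<t$. Put
\[
\pi_k(x_1,x',y)=\Big(b,\ \frac{t^2-b^2}{t^2-bx_1}\,x',\ y\Big),\qquad f_k^{\res}=f_k\circ\pi_k .
\]
The identity $|t^2-bx_1|^2-(t^2-|x_1|^2)(t^2-b^2)=t^2|x_1-b|^2$ shows that $\pi_k$ is a holomorphic retraction of $D_t$ onto $\Sigma_k\cap D_t$. It maps $D_t^\R$ into itself.

Now define the real functions
\[
f^{\res}=\sum_{k\neq0}f_k^{\res}\xi_k,\qquad g=\sum_{k\neq0}g_k\xi_k,\qquad g_k=\frac{f_k-f_k^{\res}}{i\,m\lambda_k}.
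\]
The $g_k$ are holomorphic, and $\{g,h\}=f-f_0-f^{\res}$. By Lemma~\ref{lem:poincare}, the $f_k^{\res}$ satisfy \eqref{eq:size} with $\eta'=\eta^{1+4\nu}$, up to a factor $C\delta^{-C}$.

To estimate $g_k$, note that if $F$ vanishes for $x_1=b$, then the value of $|F/(x_1-b)|$ at a point is at most $2/\delta'$ times the supremum of $|F|$ on the $x_1$-disc of radius $\delta'$ about that point. This gives $|g_k|\lesssim(R+s)^{-|k|}$ on $D_{t-\delta}$. By Lemma~\ref{lem:two} a), $|f_k-f_k^{\res}|\leq2\eta^{1-\nu}M^{|k|}$ within distance $c\delta$ of $D^\R_{t-\delta}$. Hence also $|g_k|\lesssim\eta^{1-\nu}M^{|k|}$ on $D^\R_{t-\delta}$.

Lemma~\ref{lem:size} and Cauchy's estimates now give the following bounds, for the functions and for their derivatives up to order three:
\begin{gather*}
f,\ f_0,\ f^{\res},\ g\ \lesssim\ \eta^{c\delta}\quad\text{on }W_{s-6\delta},\\
f,\ f_0\lesssim\eta^{1-\nu},\qquad g\lesssim\eta^{1-2\nu},\qquad f^{\res}\lesssim\eta^{1+2\nu}\quad\text{on }T_{s-6\delta}.
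\end{gather*}
So, for times in $[0,1]$, the flow of $g$ maps $W_{s-7\delta}$ into $W_{s-6\delta}$ and $T_{s-7\delta}$ into $T_{s-6\delta}$. Its time-one map $\varphi$ satisfies $\|\varphi-\mathrm{id}\|_{C^2}\lesssim\eta^{c\delta}$. Put $h^+=h+f_0$, $f^+=(h+f)\circ\varphi-h^+$ and $G^+=G\circ\varphi$. By \eqref{eq:lie},
\[
|f^+|\lesssim\eta^{c\delta}\ \text{ on }W_{s-7\delta},\qquad |f^+|\lesssim\eta^{1+2\nu}\ \text{ on }T_{s-7\delta}.
\]
By \eqref{eq:small}, these bounds are at most $1$ and $\eta^{1+\nu}$ respectively.

It remains to adjust the chart. With $e=\nabla f_0\circ\iota$ we have $\nabla h^+\circ\iota=\tilde m\,(\omega/r+\tilde x)$, where
\[
\tilde m=m+r\,v\cdot e,\qquad \tilde x=x+\frac{e-(v\cdot e)(\omega+rx)}{\tilde m}\in V .
\]
The real map $(x,y)\mapsto(\tilde x,y)$ differs from the identity by $\lesssim\eta^{c\delta}$ in $C^1$ on $D_{s-6\delta}$. It therefore has a real inverse $\psi\colon D_{s-8\delta}\to D_{s-7\delta}$, which maps $D^\R_{s-8\delta}$ into $D^\R_{s-7\delta}$. Put $\iota^+=\iota\circ\psi$ and $m^+=\tilde m\circ\psi$. Then $W^+_{s-8\delta}\subset W_{s-7\delta}$ and $T^+_{s-8\delta}\subset T_{s-7\delta}$. The three deviations increase by $\lesssim\eta^{c\delta}$, hence by at most $\delta$.
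\end{proof}

We can now finish the proof of part i). Let $\delta_j=\delta_0(j+1)^{-2}$, with $8\sum\delta_j\leq s_*$ and $\sum\delta_j\leq c_0/2$, and let $\eta_j=\eta_0^{(1+\nu)^j}$. If $\eta_0$ is small, then $\eta_j^{c_1\delta_j}\leq\delta_j^{C_1}$ for all $j$. Write $Av=\beta\omega$, and put
\[
m=1+r\beta y,\qquad \iota(x,y)=\Lambda^{-1}(mx,y).
\]
For $r$ small, these maps, the splitting \eqref{eq:scaled} and $G$ form a datum of level $2s_*$, size $\eta_0$ and deviation $c_0/2$.

Lemma~\ref{lem:step} can thus be applied indefinitely. We get uniformly bounded real holomorphic symplectic maps $\Phi_j$ on a fixed complex neighborhood of $O$, with $H\circ\Phi_j=h^{(j)}(I)+f^{(j)}$. By Lemma~\ref{lem:size}, $f^{(j)}\to0$ there. By Montel's theorem, a subsequence of the $\Phi_j$ converges to a real holomorphic symplectic map $\Phi$, and $H\circ\Phi$ is a function of $I$. Finally $\Phi(O)$ is a critical point of $H$ in a bounded set independent of $r$, so $\Phi(O)=O$ if $r$ is small. This proves part i).

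\subsection{The case of mixed signs}\label{subsec:mixed}
Part ii) is a consequence of the following statement.

\begin{prop}\label{prop:example}
Let $h=\omega\cdot I+\frac12I\cdot AI+\cdots$ be a real polynomial, with $\omega$ nonresonant. Suppose that a rational $2$-plane $\Pi\subset\R^n$ contains a vector $u$, with all components nonzero, such that
\[
u\cdot\omega=0,\qquad u\cdot Au\neq0,\qquad u\cdot\nabla h\geq0\ \text{ near $0$ in the orthant }\{I_j\geq0\}.
\]
Then for every $N\geq3$ there is a real analytic Hamiltonian with a $C^\infty$ Birkhoff normalization whose Birkhoff normal form is $h+O(|I|^N)$ and diverges.
\end{prop}

Indeed, under the hypotheses of part ii), $A$ maps $\omega^\perp$ isomorphically onto $v^\perp$, and $v^\perp$ contains a vector with positive components. So the vectors $u\in\omega^\perp$ for which $Au$ has positive components form a nonempty open set. They satisfy $u\cdot\nabla h\geq0$ near $0$ in the orthant, whatever the higher terms of $h$ are. The conditions $u\cdot Au\neq0$ and $u_j\neq0$ hold on a dense open subset of $\omega^\perp$, and the lines $\Pi\cap\omega^\perp$ with $\Pi$ rational are dense. Hence the proposition applies, and a finite order normalization puts the resulting Hamiltonian in the form \eqref{eq:H}.

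To prove the proposition, we insert a pendulum along each of a sequence of resonances which miss the orthant. A pendulum changes the relation between the energy and the actions everywhere outside it, so the main task is to make these relations compatible.

\subsubsection*{The resonances}
Choose $u'\in\Pi$ with $u'\cdot\omega=1$, and a real linear map $L\colon\C^n\to\C^{n-2}$ with kernel $\Pi\otimes\C$. Since $u\cdot Au\neq0$, the functions
\[
\rho=\frac{u\cdot\nabla h}{u'\cdot\nabla h},\qquad e=h(I),\qquad \ell=LI
\]
are coordinates near $0$. Write $I=\chi(\rho,e,\ell)$ on a polydisc of radius $4a$, where $a$ is small. We have $\rho\geq0$ on the orthant. Let $\cP$ be the polydisc of radius $2a$ in the space of parameters $t=(E,\ell)$.

Choose $d_j>0$, with $d_1<a/10$ and $d_{j+1}<d_j/10$, such that $u+d_ju'$ has a positive multiple $k_j\in(2\Z)^n$. Then
\begin{equation}\label{eq:res}
(u+d_ju')\cdot\nabla h=(u'\cdot\nabla h)(\rho+d_j).
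\end{equation}
The discs $\Delta_j=\{|\rho+d_j|<d_j/2\}$ are disjoint and lie in the left half-plane.

We now fix $j$ and drop this index where no confusion can arise. Constants $C_j$ may depend on $j$; the constants $C,c,\lambda,\kappa,\kappa'$ do not. As $k$ is even,
\[
\xi_k+\xi_{-k}=\mu(I)\cos(k\cdot\theta),
\]
where $\mu$ is a monomial in $I$. Put $\hat\rho=(\rho+d)/d$.

Let $\gamma$ be the real linear form which vanishes on $k$ and on a fixed complement of $\Pi$, with $\gamma(u')=\pm1$. The lines parallel to $k$ are the level sets of $(\gamma,L)$. The vector $\partial_\rho\chi$ is a nonvanishing multiple of $u-\rho u'$, so $\partial_\rho(\gamma\circ\chi)$ is $\rho+d$ times a nonvanishing function independent of $j$. With the right sign of $\gamma$ we can therefore write
\[
\gamma(\chi(\rho,t))-\gamma_0(t)=(\lambda d\,\zeta)^2,\qquad \gamma_0(t)=\gamma(\chi(-d,t)),
\]
where $\zeta(\rho,t)$ is $\hat\rho/\lambda$ times a real, nearly constant, nonvanishing function. We fix $\lambda>0$ so small that the univalent map $\zeta(\cdot,t)$ on $\Delta_j$ covers $\{|\zeta|\leq10\}$.

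By \emph{the ring} $(p,p')$ we mean the set $\{p<|\zeta|<p'\}$, and by \emph{the disc} $(p)$ the set $\{|\zeta|<p\}$. We use these words in the space of $(\rho,t)$, and also in the space of $(\gamma,t)$, where $\zeta^2=(\gamma-\gamma_0(t))/(\lambda d)^2$. Always $t\in\cP$. Unless otherwise stated, functions are bounded and holomorphic, with the sup norm.

\subsubsection*{Matching at one resonance}
For $(\gamma,t)$ in the ring $(1,9)$, the line given by $(\gamma,\ell)$ meets $\{h=E\}$ at the two points $I_\pm$ corresponding to $\pm\zeta$. Near them $\rho$ is a coordinate on the line, and $|dh/d\rho|\geq cd$ by \eqref{eq:res}. By Rouch\'e's theorem, a perturbation of $h-E$ of size $\kappa d^2$, with $\kappa$ a small constant, moves these two roots by $O(\kappa d)$. For $X=(X_0,X_1)\in\C^2$ put
\[
F_X=h-E+X_0+X_1\hat\rho .
\]
Since $|\hat\rho(I_+)-\hat\rho(I_-)|\geq c$, any two points of the line close to $I_\pm$ are the roots of $F_X$ for a unique $X$. We define the following operations.

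\begin{itemize}
\item \emph{Averaging.} For $|X|\leq\kappa d^2$, $\varepsilon$ small and $\psi\in[0,2\pi]$, the equation $F_X+\varepsilon\mu\cos\psi=0$ has two roots $I_\pm(\psi)$ near $I_\pm$ on the line. Their mean values over $\psi$ are the roots of $F_{X+Z}$ for a unique $Z=Z(\gamma,t,X,\varepsilon)$. This function is holomorphic and single-valued, and it vanishes for $\varepsilon=0$.

\item \emph{From $\rho$ to $\gamma$.} Let $B(\rho,t)$ be defined on the ring $(3,10)$, with $\|B\|\leq\kappa d^2$. The two roots of $h-E+B$ on each line determine a pair $X=\cT(B)(\gamma,t)$ on the ring $(4,9)$.

\item \emph{From $\gamma$ to $\rho$.} Let $X(\gamma,t)$ be defined on the ring $(p,8)$, with $p=1$ or $4$ and $\|X\|\leq\kappa d^2$. Substitute $\gamma=\gamma(I)$ and $I=\chi(\rho,e,\ell)$ in $F_X$. For $(\rho,t)$ in the ring $(p+1,7)$, the result is defined for $|e-E|<cd^2$, and has a single zero there, which we write $e=E-\cU(X)(\rho,t)$. If $X$ extends to the disc, so does $\cU(X)$.

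\item \emph{Projections.} Let $P$ be the regular part of the Laurent expansion in $\gamma-\gamma_0$. It maps functions on the ring $(4,8)$ to functions on the disc $(8)$, with norm at most $C$. For $B(\rho,t)$ on the ring $(2,7)$, let $SB$ be $\rho^N$ times the principal part of $B/\rho^N$, that is,
\[
SB(\rho,t)=\frac{\rho^N}{2\pi i}\oint_{|\zeta|=5/2}\frac{B(\rho',t)\,d\rho'}{\rho'^N(\rho-\rho')} .
\]
We consider $SB$ on $\mathcal O_j=(\{|\rho|<2a\}\times\cP)\setminus\{|\zeta|\leq3\}$, with the norm $\|\cdot\|_*=\sup|\cdot/\rho^N|$. Then $\|SB\|_*\leq C_j\|B\|$, the function $B-SB$ extends to the disc, and $SB=0$ exactly when $B$ extends to the disc.
\end{itemize}

The maps $\cT$ and $\cU$ are holomorphic, with $\|\cT(B)\|\leq C\|B\|$ and $\|\cU(X)\|\leq C\|X\|$. They describe the same curves in two ways, so $\cU(\cT(B))=B$ on the ring $(5,7)$ when $\|B\|/d^2$ is small. All these operations commute with conjugation.

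\begin{lem}\label{lem:one}
There are $\kappa'>0$, independent of $j$, and $\varepsilon_j^0>0$ with the following property. For $Q$ on $\Delta_j\times\cP$ with $\|Q\|<\kappa'd^2$, and for $|\varepsilon|<\varepsilon_j^0$, there is $X$ on the disc $(8)$, with $\|X\|\leq\kappa d^2/4$, such that
\begin{equation}\label{eq:match}
\cU(X+Z)=Q+b\ \text{ on the ring }(3,7),\qquad\text{where } b=S\,\cU(X+Z).
\end{equation}
Here $Z$ is evaluated at $X=X(\gamma,t)$. The functions $X$ and $b=b_j(Q,\varepsilon)$ depend holomorphically on $(Q,\varepsilon)$, are real for real data, and $\|b\|_*\leq C_j|\varepsilon|$.
\end{lem}

\begin{proof}
For $X$ on the disc $(8)$ with $\|X\|<\kappa d^2/2$, put $b(X,\varepsilon)=S\,\cU(X+Z)$, and consider the equation
\[
X=P\big[\cT\big(Q+b(X,\varepsilon)\big)-Z\big].
\]
There is no loss of domain, because $Z$ depends on $X$ pointwise. The right-hand side is bounded and holomorphic in $(X,Q,\varepsilon)$. For $\varepsilon=0$ it equals $P\cT(Q)$, which is independent of $X$, and has norm at most $\kappa d^2/8$ if $\kappa'$ is small. By Cauchy's estimates, for small $\varepsilon$ it is a contraction of the ball of radius $\kappa d^2/4$. The fixed point has all the required properties, except perhaps \eqref{eq:match}.

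Put $Y=X+Z-\cT(Q+b)$ on the ring $(4,8)$. We know that $PY=0$, and that
\[
\cU(X+Z)-\cU(X+Z-Y)=\cU(X+Z)-b-Q
\]
extends to the disc. Replace $(Q,\varepsilon)$ by $(\tau Q,\tau\varepsilon)$. All terms are then holomorphic in $\tau$ for $|\tau|\leq1$, and vanish at $\tau=0$. Suppose that $Y\not\equiv0$, and let $\tau^p(Y_0,Y_1)$ be its lowest order term. The coefficient of $\tau^p$ in the last formula is $Y_0+Y_1\hat\rho$, where $Y_0$ and $Y_1$ are even functions of $\zeta$. So this sum extends to a holomorphic function $D(\zeta)$ on the disc. Then
\[
Y_1=\frac{D(\zeta)-D(-\zeta)}{\hat\rho(\zeta)-\hat\rho(-\zeta)}\qquad\text{and}\qquad Y_0=D-Y_1\hat\rho
\]
extend too. As $P(Y_0,Y_1)=0$, both vanish, a contradiction. Hence $Y=0$. This gives \eqref{eq:match} on the ring $(5,7)$, and then on the ring $(3,7)$ by analytic continuation.
\end{proof}

\subsubsection*{Matching at all resonances}
Choose $0<\bar\varepsilon_j<\varepsilon_j^0$ so small that, for $|\varepsilon|\leq\bar\varepsilon_j$ and $\|Q\|\leq\kappa'd_j^2/2$, both the norm of $b_j(Q,\varepsilon)$ and its Lipschitz constant in $Q$ are at most $\kappa'd_j^{\,j}$. We will decrease $\bar\varepsilon_j$ a finite number of times below, always uniformly in $Q$. For $\varepsilon=(\varepsilon_j)$ in the compact space $\mathcal E=\prod_j[0,\bar\varepsilon_j]$, consider the system
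\[
B_j=b_j(Q_j,\varepsilon_j),\qquad Q_j=\sum_{i\neq j}B_i\big|_{\Delta_j\times\cP}.
\]
Since $N\geq3$, we have $\|Q_j\|\leq\frac12d_j^2\sum_i\|B_i\|_*$. So the right-hand side is a contraction of the ball $\sum\|B_j\|_*\leq\kappa'$. Its fixed point is real and depends continuously on $\varepsilon\in\mathcal E$. Put $B=\sum_jB_j$, so that $|B|\leq\kappa'|\rho|^N$.

From now on $|\rho|,|e|,|\ell_i|<3a/2$, and we regard $\zeta_j$ as a function of $I$ by taking $t=(e,\ell)$. Outside the sets $\{|\zeta_j|\leq4\}$, define $h_*(I)$ as the solution $E$ close to $h(I)$ of
\begin{equation}\label{eq:outer}
h(I)-E+B(\rho(I),E,LI)=0 .
\end{equation}
Each $B_j$ is bounded by $d_j^{\,j}$, and is holomorphic within distance $d_j/2$ of the segment $0\leq\rho\leq a$. So $B$ is $C^\infty$ for $\rho\geq0$. Therefore $h_*$ is $C^\infty$ on the closed orthant near $0$, and $h_*=h+O(|I|^N)$.

Let $X=X^{(j)}$ be given by Lemma~\ref{lem:one} for $(Q_j,\varepsilon_j)$. For $|\zeta_j|<7$, and $(z,w)$ in a fixed large polydisc, define $H_j(z,w)$ as the solution $E$, with $|E-h(I)|<cd_j^2$, of
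\begin{equation}\label{eq:inner}
h(I)-E+X_0(\gamma(I),E,LI)+X_1(\gamma(I),E,LI)\,\hat\rho(I)+\varepsilon_j(\xi_{k_j}+\xi_{-k_j})=0 .
\end{equation}
It exists and is unique by Rouch\'e's theorem, and it is real and holomorphic.

\begin{lem}\label{lem:conj}
On the set $\{4<|\zeta_j|<6,\ |e|,|\ell_i|<a,\ |z_i|,|w_i|<1\}$ there is a real holomorphic symplectic map $\phi_j$ such that $|\phi_j-\mathrm{id}|\leq C_j\varepsilon_j$ and $H_j\circ\phi_j=h_*(I)$.
\end{lem}

\begin{proof}
Let $h_0(I)$ be the solution of \eqref{eq:inner} without its last term. Then $|h_0-h|\leq C\kappa d^2$. By \eqref{eq:res} and Cauchy's estimates, $|k\cdot\nabla h_0|\geq c|k|d$ on a neighborhood of the closure of our domain. The difference $H_j-h_0$ is at most $C_j\varepsilon_j$, and has harmonics only in $\Z k$. Lemma~\ref{lem:average} gives $\phi_j$ with $H_j\circ\phi_j=h_1(I)$. It remains to show that $h_1=h_*$.

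It suffices to check this at the points $J$ of a small fixed ball on whose closure no $I_i$ vanishes. Put $E=h_1(J)$, and consider the torus $\{I=J,\ \theta\text{ real}\}$. Its image under $\phi_j$ lies in the set $\{H_j=E,\ I\in J+\C k\}$. By \eqref{eq:inner}, near the torus this set is one of the graphs $I=I_\pm(k\cdot\theta)$, on which $I\cdot d\theta$ is closed. The periods of this form over the coordinate cycles are $2\pi$ times the components of the mean value of $I_\pm(\psi)$. Since $\phi_j$ preserves periods, this mean value is $J$.

By the definition of $Z$, we get $F_{X+Z}(J)=0$. By \eqref{eq:match}, this is equation \eqref{eq:outer} at $J$. So $h_*(J)=E$.
\end{proof}

\subsubsection*{Gluing}
Let $\mathbb B\subset\C^{2n}$ be a small ball about $O$, independent of $\varepsilon$. Denote by $\cJ_0$ and $\Omega_0$ its standard complex structure and holomorphic symplectic form. Take a smooth real function $\varkappa$ equal to $0$ on $[0,9/2]$ and to $1$ on $[5,\infty)$. On the tube $U_j=\mathbb B\cap\{|\zeta_j|<6\}$ put
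\[
\Psi_j=\mathrm{id}+\varkappa(|\zeta_j|)\,(\phi_j-\mathrm{id}).
\]
For $\bar\varepsilon_j$ small this is a local diffeomorphism, and it commutes with $\sigma$. Define
\[
(\cJ,\Omega,H)=
\begin{cases}
(\Psi_j^*\cJ_0,\ \Psi_j^*\Omega_0,\ H_j\circ\Psi_j)&\text{on }U_j,\\
(\cJ_0,\ \Omega_0,\ h_*(I))&\text{outside all the sets }\{|\zeta_j|\leq5\}.
\end{cases}
\]
The two definitions agree on the overlaps by Lemma~\ref{lem:conj}.

The tensors $\cJ-\cJ_0$ and $\Omega-\Omega_0$ are sums of terms supported in the sets $\{9/2\leq|\zeta_j|\leq5\}$. We take $\bar\varepsilon_j$ so small that the $j$-th terms have $C^j$ norm at most $2^{-j}$. Then $\cJ$ and $\Omega$ are $C^\infty$ on $\mathbb B$. On the dense open set $\{\rho\neq0\}$, the Nijenhuis tensor of $\cJ$ vanishes and $\Omega$ is a closed $(2,0)$-form. By continuity the same holds everywhere. By the Newlander--Nirenberg theorem \cite{NN}, $(\mathbb B,\cJ)$ is a complex manifold, and $\Omega$ is a holomorphic symplectic form on it.

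The function $H$ is bounded, and is $\cJ$-holomorphic outside $\{\rho=0\}$, a real analytic set of real codimension two. Closed sets of zero Hausdorff measure in real codimension one are removable for bounded holomorphic functions \cite[Appendix~A1]{Chirka}. Moreover $H$ is continuous, because $H-h\to0$ as $\rho\to0$. So $H$ is holomorphic on $(\mathbb B,\cJ)$.

The involution $\sigma$ is antiholomorphic for $\cJ$, and it sends $\Omega$ and $H$ to their conjugates. Its fixed set $\mathbb B\cap\R^{2n}$ thus gets a real analytic structure, compatible with its usual smooth structure, in which $\Omega$ and $H$ are analytic. This set meets none of the tubes, because $\rho\geq0$ on it. So there $\Omega=\Omega_0$ and $H=h_*(I)$. Let $\Phi$ be a Darboux chart centered at $O$ which is analytic for the new structure. Then $H\circ\Phi^{-1}$ is a real analytic Hamiltonian on standard $\R^{2n}$, and $\Phi$ is a $C^\infty$ Birkhoff normalization of it. Its Birkhoff normal form is the Taylor series of $h_*$.

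\subsubsection*{Divergence}
It remains to choose $\varepsilon$.

\begin{lem}\label{lem:div}
Let $t_0\in\cP$ be real, and suppose that each component of $\chi(\rho,t_0)$ has at most a simple zero at $\rho=0$. Then for some $\varepsilon\in\mathcal E$ the Taylor series of $B(\rho,t_0)$ at $\rho=0^+$ diverges.
\end{lem}

\begin{proof}
We work at $t=t_0$. First we show that, for $j$ large and the other parameters fixed, $B_j\not\equiv0$ for all small $\varepsilon_j>0$.

Let primes denote derivatives along $k$, and write $F=F_X$. If $I$ is a root of $F$, the nearby root of $F+\varepsilon_j\mu\cos\psi$ is $I+sk$, where
\[
s=-\varepsilon_j\frac{\mu}{F'}\cos\psi+\varepsilon_j^2\Big(\frac{\mu\mu'}{F'^2}-\frac{\mu^2F''}{2F'^3}\Big)\cos^2\psi+O(\varepsilon_j^3).
\]
The mean value of $s$ is $\varepsilon_j^2(\mu^2/F')'/(4F')+O(\varepsilon_j^3)$. Hence, on the ring $(2,7)$,
\[
\cU(X+Z)-\cU(X)=-\frac{\varepsilon_j^2}{4\,\partial_eF}\Big(\frac{2\mu\mu'}{F'}-\frac{\mu^2F''}{F'^2}\Big)+O(\varepsilon_j^3),
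\]
where the right-hand side is evaluated on the curve $F=0$, parametrized by $\rho$. The coefficient of $\varepsilon_j^2$ is meromorphic on the disc $(7)$. We have $\partial_eF=1+O(\kappa)$ and $F'=h'+X_1\rho'/d$. So, by \eqref{eq:res} and Rouch\'e's theorem, $F'$ has exactly one zero in the disc, and $F''\neq0$ there. The curve is $O(d^2)$-close to $\chi(\rho,t_0)$, whose components have modulus at least a constant times $d$ on $\Delta_j$. Thus $\mu$ does not vanish on it if $j$ is large, and the coefficient has a double pole. Since $S\,\cU(X)=0$ and $X$ is continuous in $\varepsilon_j$, the quotient $B_j/\varepsilon_j^2$ has a nonzero limit as $\varepsilon_j\to0$. This proves the claim.

The Taylor coefficients $\beta_p(\varepsilon)$ of $B(\cdot,t_0)$ are continuous on $\mathcal E$. Suppose that the series converges for every $\varepsilon$. By Baire's theorem, for some $K$ the closed set $\{\varepsilon : |\beta_p|\leq K^p\text{ for all }p\}$ has an interior point. It then contains all sequences with certain given values of $\varepsilon_1,\dots,\varepsilon_m$.

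Take $j>m$ large, with $2d_j<1/K$. Let $\varepsilon_j>0$ be small, and let $\varepsilon_i=0$ for the other indices $i>m$. On $\{|\rho|<2d_j\}$ the function $B-B_j=B_1+\dots+B_m$ is holomorphic, and the Taylor series of $B$ converges. So $B_j$ extends holomorphically to $\Delta_j$. Since $B_j/\rho^N$ is a principal part, $B_j\equiv0$, contrary to the claim.
\end{proof}

The lemma applies to $t_0=0$, because $\partial_\rho\chi(0)=u/(u\cdot Au)$. Choose $\varepsilon$ accordingly. If the Taylor series $\hat h_*$ of $h_*$ converged, then $(\rho,\hat h_*,L)$ would be analytic coordinates. By \eqref{eq:outer}, the Taylor series of $B$ is the expression of $\hat h_*-h$ in these coordinates, so it would converge too. Hence $\hat h_*$ diverges. This proves Proposition~\ref{prop:example} and Theorem~\ref{thm:main}.

\section{The case of area-preserving maps}\label{sec:maps}

At an elliptic fixed point of a twist map, the resonances on one side of the rotation number always correspond to negative actions. Accordingly, no sign condition appears.

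\begin{thm}\label{thm:maps}
For every irrational $\alpha$ there is a real analytic area-preserving germ of $(\R^2,0)$ which is conjugate, by a $C^\infty$ area-preserving germ, to a twist map
\[
(I,\theta)\mapsto\big(I,\ \theta+2\pi\,\Theta(I)\big),\qquad \Theta(I)=\alpha+I+O(I^2),
\]
where $\Theta$ is smooth and has a divergent Taylor series. In particular, it has no analytic Birkhoff normalization.
\end{thm}

\begin{proof}
Apply the construction of Section~\ref{subsec:mixed} with
\[
h=\alpha I_1+\tfrac12I_1^2+I_2,\qquad u=(1,-\alpha),\qquad u'=(0,1),
\]
so that $\rho=I_1$. Fix $E_0>0$ so small that the circle $\Gamma=\{I_1=0,\ I_2=E_0\}$ lies in $\mathbb B\cap\R^4$, and choose $\varepsilon$ by Lemma~\ref{lem:div} with $t_0=E_0$. By \eqref{eq:outer}, the real level $\{H=E_0\}$ is given near the periodic orbit $\Gamma$ by
\[
I_2=E_0-\alpha I_1-\tfrac12I_1^2-B(I_1,E_0).
\]
The return map to the smooth section $\{\theta_2=0\}$ of this level is thus the twist map with $\Theta(I)=\alpha+I+\partial_\rho B(I,E_0)$. Now take a section through the same point of $\Gamma$ which is analytic for the new analytic structure. In analytic Darboux coordinates, its return map is an analytic area-preserving germ. The projection along the flow is a smooth area-preserving conjugacy between the two return maps.
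\end{proof}

\begin{Remark}
For two degrees of freedom the criterion is complete: smooth normalizability implies analytic normalizability for all Hamiltonians with given isoenergetically nondegenerate $(\omega,A)$ if and only if $v_1v_2>0$. This inequality says that the ratio of the two frequencies has derivatives of opposite signs along the two axes of actions. Only the case $v_1v_2=0$ is not covered by Theorem~\ref{thm:main}. If, say, $v_1=0$, take $u\perp\omega$ with $Au=(1,0)$, and choose the cubic part of $h$ so that $u\cdot\nabla h=I_1+I_1^2+I_2^2$. Then Proposition~\ref{prop:example} applies with $\Pi=\R^2$.
\end{Remark}

\begin{Remark}
For $n\geq3$ we have not decided the borderline case in which $\pm v$ lies on the boundary of the positive orthant. There are still nonzero vectors $u\perp\omega$ such that $Au$ has nonnegative components, but none of them need lie in a rational plane. Our matching argument uses such a plane to keep the parameters $(E,\ell)$ common to all the resonances.
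\end{Remark}

\begin{thebibliography}{99}

\bibitem{Berger} Berger P., Analytic pseudo-rotations II: a principle for spheres, disks and annuli, preprint, 2024.

\bibitem{BT} Bolsinov A.V., Taimanov I.A., Integrable geodesic flows with positive topological entropy, \emph{Invent. Math.} \textbf{140} (2000), 639--650.

\bibitem{Chirka} Chirka E.M., \emph{Complex analytic sets}, Kluwer, Dordrecht, 1989.

\bibitem{Eliasson} Eliasson L.H., Normal forms for Hamiltonian systems with Poisson commuting integrals -- elliptic case, \emph{Comment. Math. Helv.} \textbf{65} (1990), 4--35.

\bibitem{Fayad} Fayad B., Lyapunov unstable elliptic equilibria, \emph{J. Amer. Math. Soc.} \textbf{36} (2023), 81--106.

\bibitem{GvS} Garay M., van Straten D., The Hamiltonian normal form, arXiv:2605.20909.

\bibitem{Gong} Gong X., Existence of divergent Birkhoff normal forms of Hamiltonian functions, \emph{Illinois J. Math.} \textbf{56} (2012), 85--94.

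\bibitem{GZ} Gorni G., Zampieri G., Analytic-non-integrability of an integrable analytic Hamiltonian system, \emph{Differential Geom. Appl.} \textbf{22} (2005), 287--296.

\bibitem{IP} Ilyashenko Yu.S., Pyartli A.S., Materialization of Poincar\'e resonances and divergence of normalizing series, \emph{J. Soviet Math.} \textbf{31} (1985), 3053--3092.

\bibitem{Ito} Ito H., Convergence of Birkhoff normal forms for integrable systems, \emph{Comment. Math. Helv.} \textbf{64} (1989), 412--461.

\bibitem{Krikorian} Krikorian R., On the divergence of Birkhoff normal forms, \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} \textbf{135} (2022), 1--181.

\bibitem{MR} Martinet J., Ramis J.-P., Probl\`emes de modules pour des \'equations diff\'erentielles non lin\'eaires du premier ordre, \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} \textbf{55} (1982), 63--164.

\bibitem{NN} Newlander A., Nirenberg L., Complex analytic coordinates in almost complex manifolds, \emph{Ann. of Math.} \textbf{65} (1957), 391--404.

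\bibitem{PM} P\'erez-Marco R., Convergence or generic divergence of the Birkhoff normal form, \emph{Ann. of Math.} \textbf{157} (2003), 557--574.

\bibitem{Poincare} Poincar\'e H., \emph{Les m\'ethodes nouvelles de la m\'ecanique c\'eleste}, Vol.~I, Gauthier-Villars, Paris, 1892.

\bibitem{Russmann} R\"ussmann H., \"Uber das Verhalten analytischer Hamiltonscher Differentialgleichungen in der N\"ahe einer Gleichgewichtsl\"osung, \emph{Math. Ann.} \textbf{154} (1964), 285--300.

\bibitem{Siegel} Siegel C.L., \"Uber die Existenz einer Normalform analytischer Hamiltonscher Differentialgleichungen in der N\"ahe einer Gleichgewichtsl\"osung, \emph{Math. Ann.} \textbf{128} (1954), 144--170.

\bibitem{Vey} Vey J., Sur certains syst\`emes dynamiques s\'eparables, \emph{Amer. J. Math.} \textbf{100} (1978), 591--614.

\bibitem{Yoshino} Yoshino M., Analytic non-integrable Hamiltonian systems and irregular singularity, \emph{Ann. Mat. Pura Appl.} \textbf{187} (2008), 555--562.

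\bibitem{Zung} Zung N.T., Convergence versus integrability in Birkhoff normal form, \emph{Ann. of Math.} \textbf{161} (2005), 141--156.

\bibitem{ZungSmooth} Zung N.T., Nonresonant smooth integrable Hamiltonian systems which don't admit a local smooth Birkhoff normal form, arXiv:math/0207232.

\end{thebibliography}

\end{document}
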